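\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\renewcommand{\Re}{\mathrm{Re}\,}
\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb R}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tO}{\widetilde O}

\title{Tumbling solitons for the cubic Schr\"odinger and Klein--Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct forward global, bounded solutions of the focusing cubic Schr\"odinger
equation in $\R^{1+3}$ which satisfy
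\[ u(t,x)=e^{i(t+\gamma(t))}Q(R(t)^{-1}x)+e^{it\Delta}u_+(x)+o_{H^3}(1),\qquad t\to\infty. \]
Here $Q$ is a nonradial bound state and $R$ is an arbitrary prescribed path in $SO(3)$ with
$t|R'|+t^2|R''|\ll1$. For the cubic Klein--Gordon equation we obtain the analogous result for
every bound state, degenerate or not. The soliton is turned by the pressure of an arbitrarily
small radiation field, and its orientation can accumulate at every point of $SO(3)$. Hence soliton
resolution with time-independent profiles is false for both equations.
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the focusing cubic Schr\"odinger and Klein--Gordon equations
\begin{align}
i\partial_tu+\Delta u+|u|^2u&=0, & u&:I\times\R^3\to\mathbb C, \tag{S}\label{S}\\
\partial_t^2u-\Delta u+u-u^3&=0, & u&:I\times\R^3\to\R. \tag{KG}\label{KG}
\end{align}
They are locally well-posed in the energy spaces $H^1$ and $H^1\times L^2$, respectively, see
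\cite{Ca}, \cite{NS}. A \emph{bound state} is a real, nonzero solution $Q\in H^1(\R^3)$ of
\begin{equation}\label{eq:Q}
-\Delta Q+Q=Q^3.
\end{equation}
It yields the soliton $e^{it}Q$ of \eqref{S} and the static solution $Q$ of \eqref{KG}.
For $R\in SO(3)$ we write $Q_R(x):=Q(R^{-1}x)$, and we call a path $R\in C^2([1,\infty),SO(3))$
\emph{$\varepsilon$-slow} if
\[ t|R'(t)|+t^2|R''(t)|\le\varepsilon\quad\text{for all }t\ge1. \]
We prove that solitons can be made to follow any such path.

\begin{theorem}\label{thm:S}
There are a bound state $Q$, with $|Q|$ not radial about any point, and constants
$\varepsilon_0,C>0$, $t_0\ge1$ with the following property. For every
$\varepsilon\in(0,\varepsilon_0]$ and every $\varepsilon$-slow path $R$, Eq.~\eqref{S} has a
solution $u\in C([t_0,\infty),H^3)$ of the form
\[ u(t)=e^{i(t+\gamma(t))}Q_{R(t)}+\eta(t), \]
where $\gamma$ is real, $\gamma'(t)=O(t^{-1})$ and, for some $u_+\in H^3$,
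\[ \sup_{t\ge t_0}\|\eta(t)\|_{H^3}\le C\varepsilon^{\frac14},\qquad
\lim_{t\to\infty}\|\eta(t)-e^{it\Delta}u_+\|_{H^3}=0. \]
\end{theorem}

\begin{theorem}\label{thm:KG}
Let $Q$ be any bound state. There are $\varepsilon_0,C>0$, $t_0\ge1$ such that for every
$\varepsilon\in(0,\varepsilon_0]$ and every $\varepsilon$-slow path $R$, Eq.~\eqref{KG} has a
solution $(u,\partial_tu)\in C([t_0,\infty),H^2\times H^1)$ of the form
\[ (u,\partial_tu)(t)=(Q_{R(t)},0)+\eta(t), \]
where, for some solution $u_L$ of the free Klein--Gordon equation,
\[ \sup_{t\ge t_0}\|\eta(t)\|_{H^2\times H^1}\le C\varepsilon^{\frac14},\qquad
\lim_{t\to\infty}\|\eta(t)-(u_L,\partial_tu_L)(t)\|_{H^2\times H^1}=0. \]
\end{theorem}

Let us recall what is known about the long time behavior of these equations. Below the energy of
the ground state, i.e., of the positive solution of Eq.~\eqref{eq:Q}, the scattering solutions were
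characterized in \cite{DHR} and \cite{IMN}. For the invariant manifolds of the ground state and the
dynamics at slightly higher energies we refer to \cite{Sc}, \cite{Be}, \cite{NS}. Much less is known
about excited states. Nonradial ones exist in $\R^3$ by a theorem of Musso, Pacard and Wei
\cite{MPW}, and C\^ote and Martel \cite{CM} built multi-solitons of \eqref{KG} out of arbitrary bound
states. In all these results the solitons keep a fixed profile. The \emph{soliton resolution
conjecture}, see \cite{So}, \cite{Ta}, predicts that large solutions behave in the same way. It is
often posed for generic data only. Its unrestricted form reads as follows.

\begin{conjecture}[Soliton resolution with fixed profiles]\label{conj}
Let $u$ be a forward global solution of \eqref{S} or \eqref{KG} which is bounded in the energy
space. Then there are a free wave $u_L$ of finite energy, profiles
$\Psi_1,\dots,\Psi_n\in H^1\setminus\{0\}$ of (possibly traveling) solitary waves, phases
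$\gamma_j(t)$, and centers $x_j(t)$ with $|x_j(t)-x_k(t)|\to\infty$ for $j\ne k$, such that
\[ \Big\|u(t)-u_L(t)-\sum_{j=1}^ne^{i\gamma_j(t)}\Psi_j(\cdot-x_j(t))\Big\|_{H^1}\to0
\qquad(t\to\infty). \]
\end{conjecture}

If $\Gamma:[0,\infty)\to SO(3)$ has bounded first and second derivatives, then
$R(t)=\Gamma(c\log t)$ is $\varepsilon$-slow for small $c>0$. Thus a slow path need not converge,
and it can even accumulate at every point of $SO(3)$. This has the following consequence.

\begin{corollary}\label{cor}
Conjecture \ref{conj} is false for \eqref{S} and for \eqref{KG}. For each equation there is a
solution whose nonradiative part converges, up to a phase, to \emph{every} rotation of a nonradial
bound state along some sequence of times.
\end{corollary}

Any resolution theorem for all bounded solutions must therefore allow time-dependent rotations of
the profiles. Our results do not contradict that weaker statement, nor the conjecture for generic
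or for spatially localized data. The possibility that radiation causes a drift of the modulation
parameters was raised by Tao \cite{Ta} in his work on attractors in high dimensions. The situation
is different with damping: C\^ote and Yuan \cite{CY} showed that a solution of the damped
Klein--Gordon equation which approaches a nondegenerate bound state along one sequence of times
converges as $t\to\infty$.

The closest earlier results concern energy critical equations. For the quintic wave equation in
$\R^{1+3}$, soliton resolution is known in the radial case \cite{DKM} and, without symmetry, along a
sequence of times \cite{DJKM}. Donninger and Krieger \cite{DK} showed that the scale of the soliton
need not converge. Recently, Chen, Holmer and Shen \cite{CHS3}, \cite{CHS5} disproved resolution
with fixed profiles for critical wave equations, using packets of radiation to move a sign-changing
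stationary state; see \cite{Sh} for the critical Schr\"odinger equation. In the critical case the
elliptic problem is conformally invariant, and it is the shape of the state which oscillates, so the
failure persists when rotations are allowed. We know of no continuous family of noncongruent
solutions of Eq.~\eqref{eq:Q}. Another difference is that our linearized equations have a spectral
gap: the radiation has temporal frequencies of modulus at least $1$, whereas the rotational modes
have frequency $0$.

We use instead the force which a wave exerts on the soliton at second order in its amplitude. This
is the radiation pressure of the physics literature, see e.g.~\cite{FLR}. The main point of the paper
is that this force can be given an \emph{arbitrary} value on the whole space of neutral modes not
controlled by the energy, apart from phase and mass (Proposition \ref{prop:impulse}). For this reason
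we need no nondegeneracy of $Q$, no absence of internal modes or threshold resonances, and no
dispersive estimate for the full linearized flow.

\subsection{Roadmap of the proof}
The two equations are treated simultaneously, in four steps.
\begin{enumerate}
\item In Section \ref{sec:lin} we split off a finite-dimensional invariant space on whose complement
the linearized energy is coercive. This uses Pontryagin's theorem, as in \cite{LZ}. For \eqref{S} it
requires a spectral condition on $Q$, which we call admissibility.
\item In Section \ref{sec:pulse} we construct high frequency solutions of the linearized equation,
called pulses, and compute the impulse they transfer. As in inverse scattering \cite{EW}, an X-ray
transform appears in the limit. We deduce that finitely many impulses generate the neutral space as
a convex cone. The amplitudes are then square roots of the coefficients, a device familiar from
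\cite{Na}.
\item In Section \ref{sec:exact} we send in a pulse of amplitude $O(1/k)$ at each time $kT$, with
$T$ large. These pulses have finite total energy and exert a force of order $t^{-2}$, which is what a
slow path requires. As in \cite{DK}, the modulation is prescribed, the main part of the remainder is
integrated from $t=\infty$, and linear terms of size $1/t$ are absorbed by smallness. Pulses and
remainder are found together by Schauder's theorem.
\item In Section \ref{sec:MPW} we prove that the states of \cite{MPW} are admissible and conclude.
\end{enumerate}

\subsection{Notation}
We write $\la x\ra=(1+|x|^2)^{1/2}$, and $\la\cdot,\cdot\ra$ is the inner product of $L^2(\R^3)$. The
Schwartz space of scalar or vector functions on $\R^3$ is $\mc S$; a bound ``in $\mc S$'' holds for
every seminorm. Norms on finite-dimensional spaces are denoted by $|\cdot|$. The relation
$a\lesssim b$ stands for $a\le Cb$, and $a\simeq b$ for $a\lesssim b\lesssim a$. Every bound state $Q$
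belongs to $\mc S$, and $\{Q\neq0\}$ is dense by unique continuation. We set
$\Lambda Q:=Q+x\cdot\nabla Q$. In Sections \ref{sec:lin}--\ref{sec:exact} constants may depend on $Q$.

\section{The linearized equation}\label{sec:lin}

\subsection{First order formulation}
We introduce the $\R^2$-valued unknown $U=(U_1,U_2)$ by $U_1+iU_2=e^{-it}u$ in case \eqref{S}, and by
$U=(u,\partial_tu)$ in case \eqref{KG}. With $J(U_1,U_2):=(-U_2,U_1)$, both equations become
\begin{equation}\label{eq:U}
\partial_tU=A_0U+N(U),
\end{equation}
where the operators and the function spaces are as follows:
\[
\begin{array}{c|c|c|c|c}
 & A_0U & N(U) & \mc E & \mc H\\ \hline
\eqref{S} & ((1-\Delta)U_2,\,(\Delta-1)U_1) & |U|^2JU & H^1\times H^1 & H^3\times H^3\\
\eqref{KG} & (U_2,\,(\Delta-1)U_1) & (0,U_1^3) & H^1\times L^2 & H^2\times H^1
\end{array}
\]
We use the norm $\|U\|_{\mc H}^2=\|U\|_{\mc E}^2+\|A_0U\|_{\mc E}^2$. The group $e^{tA_0}$ is unitary on
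$\mc E$ and on $\mc H$. For $\psi$ in a bounded subset of $\mc S$, the function $e^{tA_0}\psi$ grows at
most polynomially in $\mc S$ and obeys the standard dispersive bound
\begin{equation}\label{eq:disp}
\|e^{tA_0}\psi\|_{W^{3,\infty}}\lesssim\la t\ra^{-\frac32}.
\end{equation}
Let $\bQ:=(Q,0)$ and expand $N(\bQ+v)=N(\bQ)+Vv+N_2(v)+N(v)$, with $V$ linear and $N_2$ quadratic.
The linearized operator is
\[ A:=A_0+V=\begin{pmatrix}0&L_-\\-L_+&0\end{pmatrix},\qquad L_+=-\Delta+1-3Q^2,\qquad
L_-=\begin{cases}-\Delta+1-Q^2&\eqref{S},\\ 1&\eqref{KG}.\end{cases} \]
Scaling gives $L_+\Lambda Q=-2Q$. The symplectic form and the linearized energy are
\[ \omega(U,\tilde U):=\int(U_2\tilde U_1-U_1\tilde U_2)\,dx,\qquad
B(U,\tilde U):=-\omega(AU,\tilde U)=\int(L_+U_1\,\tilde U_1+L_-U_2\,\tilde U_2)\,dx. \]
The operator $A$ is antisymmetric with respect to both forms. We record that
\begin{equation}\label{eq:N2}
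\omega(N_2(v),\phi)=\Re\int Q(2|v|^2+v^2)\bar\phi\,dx\quad\eqref{S},\qquad
\omega(N_2(v),\phi)=3\int Qv_1^2\phi_1\,dx\quad\eqref{KG},
\end{equation}
where in the first formula a pair $v$ is identified with $v_1+iv_2$.

\subsection{Spectral theory of $A$}
In this subsection eigenvectors are $\mathbb C^2$-valued, and $\omega$, $B$ are extended bilinearly.
The spectrum of $A_0$ is $\Sigma:=\{i\lambda:\lambda\in\R,\ |\lambda|\ge1\}$.

\begin{definition}\label{def:adm}
In case \eqref{KG} every bound state is called \emph{admissible}. In case \eqref{S} we call $Q$
admissible if
\begin{enumerate}
\item[(a)] $\ker L_-$ is spanned by $Q$, and
\item[(b)] $B(U,\bar U)>0$ for every eigenvector $U$ of $A$ with eigenvalue in $\Sigma$.
\end{enumerate}
\end{definition}

Until the end of Section \ref{sec:exact} we fix an admissible $Q$.

\begin{lemma}\label{lem:spec}
There are finite-dimensional, $A$-invariant, mutually $\omega$-orthogonal real spaces
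$X_0,X_c,X_h\subset\mc S$, on each of which $\omega$ is nondegenerate, such that:
\begin{enumerate}
\item $X_0=\mathrm{span}\{(0,Q),(\Lambda Q,0)\}$ in case \eqref{S}, while $X_0=\{0\}$ and
$X_c=\ker L_+\times\ker L_+$ in case \eqref{KG};
\item the spectrum of $A|_{X_c}$ lies in $i(-1,1)$, and that of $A|_{X_h}$ does not meet $i\R$;
\item $B(U,U)\gtrsim\|U\|_{\mc E}^2$ whenever $U\in\mc E$ is $\omega$-orthogonal to
$X_0\oplus X_c\oplus X_h$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case \eqref{KG} take $X_h=E_-\times E_-$, where $E_-$ is the negative spectral subspace of $L_+$.

Consider case \eqref{S}. Since $V$ is $A_0$-compact, the spectrum of $A$ outside $\Sigma$ consists of
isolated eigenvalues of finite multiplicity. It contains $0$ and is symmetric about both axes. Its
root vectors lie in $\mc S$, because they lie in every $H^s$ and $(A_0-\lambda)^{-1}$ preserves $\mc S$
for $\lambda\notin\Sigma$. Let $\Theta\ni0$ be a finite set of such eigenvalues, symmetric about both
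axes. Its Riesz projection $P_\Theta$ is real and symmetric with respect to $\omega$ and $B$. Put
$Y_\Theta:=\mc E\cap\ker P_\Theta$. A vector in $Y_\Theta$ which is $B$-orthogonal to $Y_\Theta$ is
$B$-orthogonal to $\mc E$. It thus lies in $\ker A\subset\mathrm{ran}\,P_\Theta$ and vanishes. So $B$ is
nondegenerate on $Y_\Theta$. As $B$ is a compact perturbation of the inner product, $(Y_\Theta,B)$ is
a Pontryagin space with a finite negative index $\kappa(\Theta)$.

Choose $\Theta$ with $\kappa(\Theta)$ minimal and suppose that $\kappa(\Theta)>0$. Pontryagin's
theorem \cite[Ch.~IX]{Bo} states that a unitary operator on a Pontryagin space of negative index
$\kappa$ has a nonpositive invariant subspace of dimension $\kappa$. We apply it to
$(A+\mu)(A-\mu)^{-1}$, with $\mu>0$ large, on the complexification of $Y_\Theta$. This gives an
eigenvector $U$ of $A$ with $B(U,\bar U)\le0$ and eigenvalue $\lambda\notin\Theta$. By (b),
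$\lambda\notin\Sigma$. Let $\Theta':=\Theta\cup\{\pm\lambda,\pm\bar\lambda\}$. Then $Y_\Theta$ is the
$B$-orthogonal sum of $Y_{\Theta'}$ and a finite-dimensional space on which $B$ is nondegenerate and not
positive definite. Hence $\kappa(\Theta')<\kappa(\Theta)$, a contradiction. So $\kappa(\Theta)=0$, and
$B$ is coercive on $Y_\Theta$.

The form $\omega$ is nondegenerate on $\mathrm{ran}\,P_\Theta$, and the root spaces of $\lambda,\lambda'$
are $\omega$-orthogonal unless $\lambda+\lambda'=0$. Let $X_h$ and $X_n$ be the parts of
$\mathrm{ran}\,P_\Theta$ belonging to $\Theta\setminus i\R$ and $\Theta\cap i\R$. We have $A(0,Q)=0$,
$A(\Lambda Q,0)=2(0,Q)$ and $\la Q,\Lambda Q\ra=-\frac12\|Q\|_{L^2}^2\neq0$. Thus $X_0\subset X_n$ is
invariant and symplectic, and we let $X_c$ be its $\omega$-orthogonal complement in $X_n$.
\end{proof}

Let $P_0,P_c,P_h$ be the $\omega$-orthogonal projections onto these spaces, $P:=P_0+P_c+P_h$ and
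$\Pi:=1-P$. We split $P_h=P_s+P_u$ into its stable and unstable parts. All these projections commute
with $A$, and those of finite rank have Schwartz kernels. Applying (3) to $U$ and $AU$ we get
\begin{equation}\label{eq:coerc}
\mc B(U):=B(U,U)+B(AU,AU)\simeq\|U\|_{\mc H}^2\qquad\text{for }U\in\mc H,\ PU=0.
\end{equation}

\subsection{The solution operator in a moving frame}
A \emph{frame} is a pair $g=(\gamma,R)\in\R\times SO(3)$, with $\gamma=0$ in case \eqref{KG}. It acts by
$gU(x):=e^{\gamma J}U(R^{-1}x)$. This action is unitary on $\mc H$, preserves $\omega$, and commutes with
$A_0$ and $N$. The operator $V_g:=gVg^{-1}$ is multiplication by a matrix function which is
bounded and Lipschitz in $g$ with values in $\mc S$. For a $C^1$ path of frames we write
$|g'|:=|\gamma'|+|R'|$ and
\[ D(t):=g(t)^{-1}\partial_tg(t)=\gamma'(t)J-(R(t)^{-1}R'(t)x)\cdot\nabla. \]
The operators $PD$ and $DP$ are bounded on $\mc H$ with norm $O(|g'|)$.

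\begin{lemma}\label{lem:linear}
There is an $\varepsilon_1>0$ with the following property. Suppose that $t_0\ge1$, that
$|g'(t)|\le\varepsilon_1/t$ on $[t_0,\infty)$, and that $F:[t_0,\infty)\to\mc H$ is weakly continuous with
$\|F(t)\|_{\mc H}\le t^{-2}$. Let $S(t,s)$ be the propagator of $A_0+g(V+PD)g^{-1}$ on $\mc H$. Then
\begin{equation}\label{eq:solop}
w(t):=-\int_t^\infty g(t)^{-1}S(t,s)g(s)\Pi F(s)\,ds
\end{equation}
belongs to $C([t_0,\infty),\mc H)$ and satisfies
\[ \partial_tw+\Pi Dw=Aw+\Pi F,\qquad Pw=0,\qquad \|w(t)\|_{\mc H}\lesssim t^{-1}. \]
\end{lemma}

\begin{proof}
The perturbation $g(V+PD)g^{-1}$ is bounded and norm continuous in $t$, on $\mc H$ and on the higher
Sobolev spaces. So $S$ exists and preserves regularity. Let $U(t)=S(t,s)g(s)\Pi U_0$ and
$v=g^{-1}U$. Then $\partial_tv+\Pi Dv=Av$. Hence $(Pv)'=APv$ and $Pv\equiv0$.

The quadratic form $\mc B(g(t)^{-1}\,\cdot\,)$ is obtained from $\mc B$ by replacing $V$ with $V_{g(t)}$.
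Its derivative in $t$ is therefore $O(|g'|)$ as a form on $\mc H$, and $A_0+V_{g(t)}$ is antisymmetric
with respect to it. For smooth $U_0$ we obtain
$|\frac{d}{dt}\mc B(v(t))|\lesssim\varepsilon_1t^{-1}\|v(t)\|_{\mc H}^2$. If $\varepsilon_1$ is small,
\eqref{eq:coerc}, Gronwall's inequality and density give
\begin{equation}\label{eq:prop}
\|S(t,s)g(s)\Pi\|_{\mc H\to\mc H}\lesssim(s/t)^{\frac12},\qquad t_0\le t\le s.
\end{equation}
The lemma now follows from Duhamel's principle.
\end{proof}

\section{Construction of the pulses}\label{sec:pulse}

\begin{definition}
A \emph{pulse} is a solution $\zeta:\R\to\mc S$ of $\partial_t\zeta=A\zeta$ such that $e^{-tA_0}\zeta(t)$
is bounded in $\mc S$ and converges in $\mc S$ as $t\to\infty$, and such that for all $\alpha,n$ there is
a $C$ with
\begin{equation}\label{eq:local}
|\partial_x^\alpha\zeta(t,x)|\le C\la t\ra^{-n}\la x\ra^C.
\end{equation}
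Its \emph{impulse} is
\[ I(\zeta):=\int_\R e^{-tA}P_cN_2(\zeta(t))\,dt\in X_c. \]
\end{definition}

The integral converges since $e^{tA}$ grows polynomially on $X_c$. Pulses form a real vector space
which is invariant under time translations. For $\phi\in X_c$ we have
\begin{equation}\label{eq:Idual}
\omega(I(\zeta(\cdot-s)),\phi)=\int_\R\omega\big(N_2(\zeta(t)),e^{(t+s)A}\phi\big)\,dt.
\end{equation}

\subsection{High frequency pulses}
For $\phi\in X_c$ put $\rho_\phi(t,x):=Q(x)(e^{tA}\phi)_1(x)$. We also set
\[ (E(\xi),v_K,\theta,c_*):=\begin{cases}(1+|\xi|^2,\ 2K,\ 0,\ 2)&\eqref{S},\\
(\la\xi\ra,\ 1,\ 1,\ \frac32)&\eqref{KG}.\end{cases} \]

\begin{lemma}\label{lem:pulse}
Let $e\in\R^3$ be a unit vector and $h(x)=\int\hat h(\xi)e^{i\xi\cdot x}d\xi$ with
$\hat h\in C_c^\infty(\R^3)$. For large $K$ there is a pulse $\zeta_K$ whose Fourier transform in time is
supported in $\{\pm E(\xi):\xi\in Ke+\mathrm{supp}\,\hat h\}$, such that for all $s\in\R$ and
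$\phi\in X_c$
\begin{equation}\label{eq:Xray}
\lim_{K\to\infty}v_K\,\omega(I(\zeta_K(\cdot-s)),\phi)
=c_*\int_{\R^3}|h(x)|^2\int_\R\rho_\phi(s+\theta\tau,x+\tau e)\,d\tau\,dx.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Stationary waves.} Let $\kappa=|\xi|\ge1$, $G_\kappa:=(-\Delta-\kappa^2-i0)^{-1}$ and
$\tilde G_\kappa:=(-\Delta+2+\kappa^2)^{-1}$. With $r=|x-y|$, the kernels are $e^{i\kappa r}/(4\pi r)$ and
$e^{-\sqrt{2+\kappa^2}\,r}/(4\pi r)$. Their $\kappa$-derivatives of order $j\ge1$ are $O(\la r\ra^{j-1})$,
uniformly in $\kappa$. Moreover, as operators on $L^2$,
\[ \|\la x\ra^{-1}G_\kappa\la x\ra^{-1}\|+\|\tilde G_\kappa\|\lesssim\kappa^{-1}, \]
see \cite{Ag}. Consider the equations
\begin{align*}
a_\xi&=e^{i\xi\cdot x}+G_\kappa Q^2(2a_\xi+b_\xi), & b_\xi&=\tilde G_\kappa Q^2(a_\xi+2b_\xi) &&\eqref{S},\\
a_\xi&=e^{i\xi\cdot x}+3G_\kappa Q^2a_\xi, & b_\xi&=0&&\eqref{KG}.
\end{align*}
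For large $\kappa$ we multiply by $Q$ and solve for $(Qa_\xi,Qb_\xi)\in L^2$ by a Neumann series. The
$\kappa$-derivatives of $QG_\kappa Q$ and $Q\tilde G_\kappa Q$ are uniformly bounded in Hilbert--Schmidt
norm. So each $\xi$-derivative of $(Qa_\xi,Qb_\xi)$ is uniformly bounded in $L^2$. Inserting this into
the equations, we find, uniformly for large $\kappa$,
\begin{equation}\label{eq:ab}
|\partial_\xi^\beta(a_\xi,b_\xi)(x)|\le C_\beta\la x\ra^{|\beta|},\qquad
\|\la x\ra^{-1}(a_\xi-e^{i\xi\cdot x},b_\xi)\|_{L^2}\lesssim\kappa^{-1}.
\end{equation}
By interior elliptic estimates, the mixed derivatives in $x$ and $\xi$ are polynomially bounded in $x$
as well, locally uniformly in $\xi$.

\emph{Definition of the pulse.} Put
\[ (\mathbf a,\mathbf b)(t,x):=\int\hat h(\xi-Ke)e^{-itE(\xi)}(a_\xi,b_\xi)(x)\,d\xi. \]
Let $\zeta_K:=\mathbf a+\bar{\mathbf b}$ in case \eqref{S}, where the linearized equation reads
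$i\partial_t\zeta=(1-\Delta-2Q^2)\zeta-Q^2\bar\zeta$ in complex notation. In case \eqref{KG} let
$\zeta_K:=\Re(\mathbf a,\partial_t\mathbf a)$. Then $\partial_t\zeta_K=A\zeta_K$, and the support property is
clear. Since $\nabla E\ne0$ on the domain of integration, integration by parts in $\xi$ yields
\eqref{eq:local}. In particular, $V\zeta_K(t)$ decays in $\mc S$ faster than any power of $|t|$.

Let $\zeta_K^0$ be the free wave obtained by replacing $(a_\xi,b_\xi)$ with $(e^{i\xi\cdot x},0)$. Then
\[ \zeta_K(t)=\zeta_K^0(t)+\int_{-\infty}^te^{(t-t')A_0}V\zeta_K(t')\,dt'. \]
Indeed, insert the factor $e^{-\epsilon(t-t')}$ and integrate in $t'$ for fixed $\xi$. This produces the
resolvents $(-\Delta-\kappa^2-i\epsilon)^{-1}$ and $(-\Delta+2+\kappa^2-i\epsilon)^{-1}$ in case \eqref{S},
and $(-\Delta+1-(E+i\epsilon)^2)^{-1}$ in case \eqref{KG}. As $\epsilon\to0+$ we recover the equations for
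$a_\xi,b_\xi$. The formula shows that $e^{-tA_0}\zeta_K(t)$ is bounded and convergent in $\mc S$, so
$\zeta_K$ is a pulse.

\emph{The limit.} We substitute $t=\tau/v_K$ in \eqref{eq:Idual}. As $K\to\infty$, the phases
$[E(Ke+\xi)-E(Ke)]/v_K$ converge to $e\cdot\xi$ in $C^\infty_{\mathrm{loc}}$. By \eqref{eq:ab} and integration
by parts,
\[ |(\mathbf a,\mathbf b)(\tau/v_K,x)|\le C_n\la\tau\ra^{-n}\la x\ra^n \]
uniformly in $K$. Furthermore, for fixed $\tau$,
\[ (\mathbf a,\mathbf b)(\tau/v_K,x)=\big(e^{iKe\cdot x-iE(Ke)\tau/v_K}h(x-\tau e),\,0\big)+o(1)
\quad\text{in }\la x\ra L^2. \]
We insert this into \eqref{eq:N2}. The terms containing $e^{\pm2iKe\cdot x}$ tend to zero by the
Riemann--Lebesgue lemma. Thus the integrand in \eqref{eq:Idual} tends to
$c_*\int|h(x-\tau e)|^2\rho_\phi(s+\theta\tau,x)\,dx$, and dominated convergence in $\tau$ gives
\eqref{eq:Xray}.
\end{proof}

\subsection{Prescribing the impulse}
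The impulse is quadratic, so its direction cannot be reversed by changing the sign of the pulse. The
next lemma shows that both directions occur nevertheless.

\begin{lemma}\label{lem:sign}
For every $\phi\in X_c\setminus\{0\}$ there are $h,e,s$ for which the right-hand side of
\eqref{eq:Xray} is positive.
\end{lemma}

\begin{proof}
The inner integral in \eqref{eq:Xray} is continuous and polynomially bounded in $x$, and the
permitted functions $h$ are dense in $\mc S$. So it suffices to make the inner integral positive for
one choice of $x,e,s$. We use two consequences of the Fourier slice theorem. A real function
$\rho\in\mc S\setminus\{0\}$ has a nonzero integral over some line. If also $\int\rho\,dx=0$, then its
integrals over the parallel lines have mean zero, so one of them is positive.

In case \eqref{S} we have $\int\rho_\phi(t,x)\,dx=\omega((0,Q),e^{tA}\phi)=0$ for all $t$. So we are done
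unless $\rho_\phi\equiv0$. In that case $(e^{tA}\phi)_1\equiv0$, and differentiating at $t=0$ gives
$L_-\phi_2=0$. By Definition \ref{def:adm}(a), $\phi\in X_0\cap X_c=\{0\}$, which is excluded.

In case \eqref{KG} we have $\rho_\phi(t)=Q\phi_1+tQ\phi_2$ with $\phi_1,\phi_2\in\ker L_+$. If $\phi_2\ne0$,
choose a line over which $Q\phi_2$ has a nonzero integral. The inner integral is then a nonconstant
affine function of $s$, and we choose $s$ accordingly. If $\phi_2=0$, then $Q\phi_1\ne0$ and
$\int Q\phi_1\,dx=-\frac12\la L_+\Lambda Q,\phi_1\ra=0$, so some line integral is positive.
\end{proof}

\begin{proposition}\label{prop:impulse}
There is a continuous map $y\mapsto\zeta_y$ from $X_c$ into a finite-dimensional space of pulses such
that $I(\zeta_y)=y$ and $|\zeta_y|\lesssim|y|^{1/2}$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:sign} and compactness of the unit sphere of $X_c$, there are finitely many triples
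$(h_j,e_j,s_j)$ such that the maximum of the corresponding linear functionals \eqref{eq:Xray} is
positive on that sphere. Let $\zeta^j:=\zeta_{K_j}(\cdot-s_j)$ be the associated pulses and
$I_j:=I(\zeta^j)$. If the $K_j$ are large, then
\[ \max_j\omega(I_j,\phi)>0\quad\text{for all }\phi\in X_c\setminus\{0\}. \]
As $\omega$ is nondegenerate on $X_c$, the convex cone generated by the $I_j$ lies in no closed
half-space, and so it equals $X_c$. Hence there are linear functionals $l_j$ with $y=\sum_jl_j(y)I_j$.
Writing $-\sum_jI_j$ as an element of the cone, we also find $\beta_j\ge1$ with $\sum_j\beta_jI_j=0$. For
large $C$ the continuous functions $\alpha_j(y):=l_j(y)+C\beta_j|y|$ are nonnegative, and
$y=\sum_j\alpha_j(y)I_j$.

We may choose the $K_j$ so far apart that the temporal Fourier supports of the $\zeta^j$, which are
symmetric sets, have mutual distances at least $2$. For $i\ne j$, a product of components of $\zeta^i$
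and $\zeta^j$ then has no temporal frequencies in $(-2,2)$. On the other hand, the entries of
$e^{-tA}|_{X_c}$ are combinations of functions $t^me^{i\lambda t}$ with $|\lambda|<1$. Thus there are no cross
terms in the impulse of $\zeta_y:=\sum_j\alpha_j(y)^{1/2}\zeta^j$, and $I(\zeta_y)=\sum_j\alpha_j(y)I_j=y$.
\end{proof}

\section{Construction of an exact solution}\label{sec:exact}

We use three parameters $T\ge2$, $M\ge1$ and $\delta>0$, which will be chosen in this order. We always
assume $M\delta^{1/2}\le1$. Implicit constants are independent of all three, and $C_T$ denotes
constants that may depend on $T$. Let $R$ be a $\delta^2$-slow path. We set $t_0:=T/2$ and
\[ s_k:=kT,\qquad J_k:=[s_k-\tfrac T2,s_k+\tfrac T2],\qquad k\ge1. \]

\subsection{The ansatz}
Let $\mc Y:=\la x\ra L^2(\R^3,\R^2)$, so that the embedding $\mc H\subset\mc Y$ is compact. Our unknown is
a pair $(w,y)$, $y=(y_k)_{k\ge1}$, in the set
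\[ \mc K:=\big\{(w,y):\ \|w(t)\|_{\mc H}\le M\delta t^{-1}\text{ for }t\ge t_0,\quad
|y_k|\le\delta s_k^{-2}\text{ for }k\ge1\big\}. \]
This is a closed convex subset of the Fr\'echet space $C([t_0,\infty),\mc Y)\times X_c^{\mathbb N}$, with
locally uniform convergence in the first factor and the product topology in the second. To each
$(w,y)\in\mc K$ we associate a frame, a corrector and a radiation field.

\emph{The frame} is $g(t):=(\gamma(t),R(t))$, where
\[ \gamma(t_0)=0,\qquad\gamma'(t)(0,Q)=AP_0w(t). \]
This makes sense because $AX_0\subset\R(0,Q)$, and it gives $\gamma=0$ in case \eqref{KG}. We have
\begin{equation}\label{eq:g}
|g'(t)|\lesssim M\delta t^{-1}.
\end{equation}

\emph{The corrector} is $q(t):=(0,q_2(t))$, where $q_2\perp\ker L_-$ solves
\[ L_-q_2=-(R^{-1}R'x)\cdot\nabla Q. \]
The matrix $R^{-1}R'$ is antisymmetric, so the right-hand side is orthogonal to $Q$. In case \eqref{S}
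the equation is thus solvable by Definition \ref{def:adm}(a). The function $q$ depends linearly on
$R^{-1}R'$ and takes values in a fixed finite-dimensional subspace of $\mc S$. We have
\begin{equation}\label{eq:q}
D\bQ=Aq+AP_0w,\qquad t|q(t)|+t^2|q'(t)|\lesssim\delta^2.
\end{equation}

\emph{The radiation field} is
\[ Z(t):=\sum_{k\ge1}Z_k(t),\qquad Z_k(t):=g(s_k)\zeta_{y_k}(t-s_k),\qquad z(t):=g(t)^{-1}Z(t). \]

\begin{lemma}\label{lem:Z}
The series for $Z$ converges in $\mc H$, uniformly in $t\ge t_0$ and $(w,y)\in\mc K$. We have
\[ \|Z(t)\|_{\mc H}\lesssim\delta^{\frac12},\qquad\|Z(t)\|_{W^{3,\infty}}\lesssim\delta^{\frac12}t^{-1}, \]
and $e^{-tA_0}Z(t)$ converges in $\mc H$ as $t\to\infty$.
\end{lemma}

\begin{proof}
We can write $Z_k(t)=e^{(t-s_k)A_0}\psi_k(t)$, where $\psi_k(t)=O(\delta^{1/2}s_k^{-1})$ in $\mc S$ and
$\psi_k(t)$ converges as $t\to\infty$. Unitarity and \eqref{eq:disp} give
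\[ |(Z_j(t),Z_k(t))_{\mc H}|=|(e^{(s_k-s_j)A_0}\psi_j(t),\psi_k(t))_{\mc H}|
\lesssim\delta s_j^{-1}s_k^{-1}\la j-k\ra^{-\frac32}. \]
By Schur's test, $\|\sum_{k=n}^{n'}Z_k(t)\|_{\mc H}^2\lesssim\delta\sum_{k\ge n}s_k^{-2}$. This proves the
uniform convergence and the first bound. The last assertion follows because each term
$e^{-tA_0}Z_k(t)=e^{-s_kA_0}\psi_k(t)$ converges. Finally, treating $s_k\ge t/2$ and $s_k<t/2$ separately,
\[ \|Z(t)\|_{W^{3,\infty}}\lesssim\delta^{\frac12}\sum_ks_k^{-1}\la t-s_k\ra^{-\frac32}
\lesssim\delta^{\frac12}\big(t^{-1}+t^{-\frac32}\log(2+t)\big). \qedhere \]
\end{proof}

We look for a solution of Eq.~\eqref{eq:U} of the form
\begin{equation}\label{eq:ansatz}
U=g(\bQ+v),\qquad v:=q+z+w.
\end{equation}
Then Eq.~\eqref{eq:U} is equivalent to $(\partial_t+D)v+D\bQ=Av+N_2(v)+N(v)$. Since
$\partial_tZ_k=(A_0+V_{g(s_k)})Z_k$, we have
\[ (\partial_t+D)z=Az-r,\qquad r(t):=g(t)^{-1}\sum_k(V_{g(t)}-V_{g(s_k)})Z_k(t). \]
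In view of \eqref{eq:q}, the equation to be solved is
\begin{equation}\label{eq:w}
(\partial_t+D)w=A(1-P_0)w+f,\qquad f:=N_2(v)+N(v)+r-(\partial_t+D)q.
\end{equation}

\subsection{Estimates for the source terms}
The leading term in $f$ is the radiation pressure $N_2(z)$.

\begin{lemma}\label{lem:f}
For $(w,y)\in\mc K$ and $t\ge t_0$ we have $\|N_2(z)\|_{\mc H}\lesssim\delta t^{-2}$ and
\[ \|f-N_2(z)\|_{\mc H}+\|PDw\|_{\mc H}+\|DPw\|_{\mc H}\lesssim M\delta^{\frac32}t^{-2}. \]
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{lem:Z}, since $N_2$ contains the factor $Q$. We have
$\|q+w\|_{\mc H}\lesssim M\delta t^{-1}\le\delta^{1/2}t^{-1}$. Every monomial in $N_2(v)-N_2(z)$ and
$N(v)-N(z)$ contains a factor $q+w$ and at least one further factor $z$ or $q+w$. We estimate $z$ in
$W^{3,\infty}$ and use that $H^2$ and $H^3$ are algebras. These monomials are then
$O(M\delta^{3/2}t^{-2})$ in $\mc H$. Also,
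\[ \|N(z)\|_{\mc H}\lesssim\|z\|_{W^{3,\infty}}^2\|z\|_{\mc H}\lesssim\delta^{\frac32}t^{-2}. \]
By \eqref{eq:g} and \eqref{eq:q}, the terms $(\partial_t+D)q$, $PDw$ and $DPw$ are $O(M^2\delta^2t^{-2})$.
Finally, \eqref{eq:g} and \eqref{eq:local} give
\[ \|r(t)\|_{\mc H}\lesssim M\delta^{\frac32}\sum_k|\log(t/s_k)|\,s_k^{-1}\la t-s_k\ra^{-5}
\lesssim M\delta^{\frac32}t^{-2}, \]
because $s_k^{-1}\lesssim t^{-1}\la t-s_k\ra$ and $|\log(t/s_k)|\lesssim t^{-1}\la t-s_k\ra^2$.
\end{proof}

The finite-dimensional part of Eq.~\eqref{eq:w} is driven by $F:=P(f-Dw)$. The total impulse received
during $J_k$ is
\[ m_k:=\int_{J_k}e^{(s_k-s)A}P_cF(s)\,ds. \]
We show next that it comes almost entirely from the $k$-th pulse.

\begin{lemma}\label{lem:m}
For $(w,y)\in\mc K$ and $k\ge1$ we have
$|m_k-y_k|\lesssim(T^{-1}+C_TM\delta^{\frac12})\,\delta s_k^{-2}$.
\end{lemma}

\begin{proof}
Choose $d$ with $\|e^{tA}|_{X_c}\|\lesssim\la t\ra^d$ and let $t\in J_k$, so that $t\simeq s_k$. We have
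\[ z(t)-\zeta_{y_k}(t-s_k)=\big(g(t)^{-1}g(s_k)-1\big)\zeta_{y_k}(t-s_k)+\sum_{j\ne k}g(t)^{-1}Z_j(t). \]
By \eqref{eq:g}, the frames $g(t)$ and $g(s_k)$ differ by $O(M\delta)$. For $j\ne k$ we have
$|t-s_j|\ge|j-k|T/2$ and $s_j^{-1}\le(1+|j-k|)s_k^{-1}$. Thus \eqref{eq:local} gives
\[ |z(t,x)-\zeta_{y_k}(t-s_k,x)|\lesssim(M\delta+T^{-d-2})\,\delta^{\frac12}s_k^{-1}\la x\ra^C. \]
Both functions on the left are $O(\delta^{1/2}s_k^{-1})$ in $L^\infty$. Together with Lemma \ref{lem:f}
this yields
\[ |P_cF(t)-P_cN_2(\zeta_{y_k}(t-s_k))|\lesssim(M\delta^{\frac12}+T^{-d-2})\,\delta s_k^{-2}. \]
Applying $e^{(s_k-t)A}$ and integrating over $J_k$ costs a factor $T^{d+1}$. It remains to note that, by
Proposition \ref{prop:impulse} and \eqref{eq:local},
\[ \int_{-T/2}^{T/2}e^{-tA}P_cN_2(\zeta_{y_k}(t))\,dt=y_k+O(T^{-1}|y_k|). \qedhere \]
\end{proof}

\subsection{The fixed point argument}

\begin{theorem}\label{thm:general}
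Let $Q$ be admissible. There are $t_0\ge1$ and $\delta_0,C>0$ such that for every
$\delta\in(0,\delta_0]$ and every $\delta^2$-slow path $R$ the following holds. There exist a solution
$U\in C([t_0,\infty),\mc H)$ of Eq.~\eqref{eq:U}, a path of frames $g=(\gamma,R)$ with
$|\gamma'(t)|\le C\delta/t$, and $U_+\in\mc H$ such that
\[ \sup_{t\ge t_0}\|U(t)-g(t)\bQ\|_{\mc H}\le C\delta^{\frac12},\qquad
\lim_{t\to\infty}\|U(t)-g(t)\bQ-e^{tA_0}U_+\|_{\mc H}=0. \]
\end{theorem}

\begin{proof}
We define a map $(w,y)\mapsto(\tilde w,\tilde y)$ on $\mc K$. Let $\Pi\tilde w$ be given by
\eqref{eq:solop} with the source term $f-DPw$, and set
\begin{align*}
\tilde y_k&:=y_k-m_k,\\
P_0\tilde w(t)&:=-\int_t^\infty P_0F(s)\,ds,\\
P_h\tilde w(t)&:=\int_{t_0}^te^{(t-s)A}P_sF(s)\,ds-\int_t^\infty e^{(t-s)A}P_uF(s)\,ds,\\
P_c\tilde w(t)&:=\int_{s_k-T/2}^te^{(t-s)A}P_cF(s)\,ds-\frac{t-s_k+T/2}{T}\,e^{(t-s_k)A}m_k,\qquad t\in J_k.
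\end{align*}
The last function vanishes at both ends of each $J_k$. Hence $\tilde w\in C([t_0,\infty),\mc H)$.

\emph{The map preserves $\mc K$.} By Lemma \ref{lem:f}, $|F|+\|f-DPw\|_{\mc H}\lesssim\delta t^{-2}$. If
$M\delta$ is small, Lemma \ref{lem:linear} applies and gives $\|\Pi\tilde w\|_{\mc H}\lesssim\delta t^{-1}$.
Moreover, $|P_0\tilde w|\lesssim\delta t^{-1}$, $|P_h\tilde w|\lesssim\delta t^{-2}$ and
$|P_c\tilde w|\le C_T\delta t^{-2}$. Thus
\begin{equation}\label{eq:wt}
\|\tilde w(t)\|_{\mc H}\le C_T\delta t^{-1},
\end{equation}
with $C_T$ independent of $M$. We first fix $T$ so that the term $T^{-1}$ in Lemma \ref{lem:m}
contributes at most $\frac12\delta s_k^{-2}$. Next we take $M$ larger than the constant in
\eqref{eq:wt}. For all sufficiently small $\delta$ we then have $(\tilde w,\tilde y)\in\mc K$.

\emph{Compactness.} The equations satisfied by $\tilde w$ show that $\partial_t\tilde w$ is bounded in
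$\mc Y$, uniformly on $\mc K$. By \eqref{eq:wt} and the theorems of Arzel\`a--Ascoli and Tychonoff, the
image of $\mc K$ is relatively compact.

\emph{Continuity.} Let $(w^n,y^n)\to(w,y)$ in $\mc K$. Then $w^n(t)\rightharpoonup w(t)$ in $\mc H$ for
each $t$, and $\gamma^n\to\gamma$ in $C^1_{\mathrm{loc}}$. By Proposition \ref{prop:impulse} and Lemma
\ref{lem:Z}, $Z^n(t)\to Z(t)$ in $\mc H$. Likewise $r^n(t)\to r(t)$. The maps $N_2$ and $N$ are weakly
sequentially continuous on $\mc H$ by Rellich's theorem. So $F^n(t)\to F(t)$, and $f^n(t)-D^nPw^n(t)$
converges weakly to $f(t)-DPw(t)$. The path $R$ does not depend on $n$, so the perturbations
$g^n(V+PD^n)(g^n)^{-1}$ converge in operator norm, locally uniformly in $t$. Hence so do the
propagators. Dominated convergence, based on \eqref{eq:prop} and Lemma \ref{lem:f}, now gives
$\tilde y^n_k\to\tilde y_k$ and $\tilde w^n(t)\rightharpoonup\tilde w(t)$. By compactness,
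$\tilde w^n\to\tilde w$ in $C([t_0,\infty),\mc Y)$.

\emph{Conclusion.} The Schauder--Tychonoff theorem provides a fixed point $(w,y)$. There $m_k=0$ for
all $k$, and therefore
\[ \partial_tPw=A(1-P_0)Pw+P(f-Dw),\qquad\partial_t\Pi w+\Pi D\Pi w=A\Pi w+\Pi(f-DPw). \]
The sum of these equations is Eq.~\eqref{eq:w}. So \eqref{eq:ansatz} defines a solution
$U\in C([t_0,\infty),\mc H)$ of Eq.~\eqref{eq:U}. Since $\|U-g\bQ-Z\|_{\mc H}\lesssim M\delta t^{-1}$, the
remaining claims follow from Lemma \ref{lem:Z}.
\end{proof}

With $\delta=\varepsilon^{1/2}$ this proves Theorem \ref{thm:KG}. In case \eqref{S} we have
$e^{it}e^{tA_0}=e^{it\Delta}$, so the conclusion of Theorem \ref{thm:S} holds for every admissible $Q$. It
remains to find a nonradial one.

\section{An admissible nonradial bound state}\label{sec:MPW}

In this section $L_-=-\Delta+1-Q^2$. Let $W$ be the positive radial solution of Eq.~\eqref{eq:Q}. We
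recall that $W+|\nabla W|\lesssim e^{-|x|}$, that $-\Delta+1-W^2$ is nonnegative with kernel spanned by
$W$, and that the kernel of $-\Delta+1-3W^2$ is spanned by the $\partial_jW$, see \cite{We}, \cite{Kw}.

\subsection{The Musso--Pacard--Wei states}
Fix an integer $k\ge7$ and let $\sigma:=2\sin(\pi/k)<1$. Suppose that $\ell,\bar\ell>0$ and
$m,n\in\mathbb N$ satisfy
\begin{equation}\label{eq:closure}
\sigma m\ell=(2n-1)\bar\ell.
\end{equation}
We define a graph in the plane $\{x_3=0\}$. The \emph{inner polygon} is a regular $k$-gon centered at $0$
with edges of length $\bar\ell$. From each of its corners a \emph{spoke}, made of $m$ edges of length
$\ell$, points radially outward. The ends of the spokes are the corners of the \emph{outer polygon}. By
\eqref{eq:closure} its sides have length $2n\bar\ell$, and we divide each into $2n$ edges of length
$\bar\ell$. Each vertex $z_a^0$ carries a sign $\iota_a$. It is $+1$ on the spokes, including their ends,
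and alternates along the outer polygon.

\begin{theorem}[Musso--Pacard--Wei \cite{MPW}, see also {\cite[Section 2]{AMW}}]\label{thm:MPW}
Along a sequence $\ell\to\infty$ there are $\bar\ell=\ell+\log\sigma+o(1)$, integers $m,n\le\ell^C$
satisfying \eqref{eq:closure}, and bound states $Q=Q^{(\ell)}$, invariant under the rotation by $2\pi/k$
about the $x_3$-axis, such that
\[ \Big\|Q-\sum_a\iota_aW(\cdot-z_a^0)\Big\|_{L^\infty}\to0. \]
\end{theorem}

For large $\ell$ the set $\{|Q|>W(0)/2\}$ has diameter at least $\ell$ and lies within a bounded distance
of a plane. Hence $|Q|$ is not radial about any point. The kernel of $L_+$ at these states is studied in
\cite{AMW}. What we need is different, and we derive it from Theorem \ref{thm:MPW} alone.

\begin{proposition}\label{prop:adm}
For large $\ell$, the state $Q^{(\ell)}$ is admissible for \eqref{S}.
\end{proposition}

From now on constants are independent of $\ell$. We write $\tO(\cdot)$ for a bound up to a power of
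$\ell$, and we call a quantity \emph{negligible} if it is $O(e^{-c\ell})$ for some $c>0$. The number of
vertices is $\tO(1)$.

Nonadjacent vertices have distance at least $(1+c)\ell$. This is clear on a single straight segment of
the graph. For two segments with a common end it holds because they form an angle of at least
$\frac\pi2-\frac\pi k>\frac\pi3$. Points at radii $r,r'\ge\bar\ell/\sigma$ on spokes forming an angle
$\vartheta\ge2\pi/k$ have distance at least $2\sqrt{rr'}\sin(\vartheta/2)$, which suffices unless they are
neighboring inner corners. In the remaining cases the distance is $\gtrsim m\ell$. Here $m\to\infty$,
since $\sigma m/(2n-1)=\bar\ell/\ell$ tends to $1$ without being equal to $1$.

Let $z_a$ maximize $\iota_a\la Q,W(\cdot-z)\ra$ over $|z-z_a^0|\le1$, with the choices made compatibly with
the rotation symmetry. As $W*W$ has a strict maximum at $0$, we have $z_a=z_a^0+o(1)$ uniformly in $a$.
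With $W_a:=W(\cdot-z_a)$ it follows that
\begin{equation}\label{eq:center}
\la Q,\nabla W_a\ra=0,\qquad\varphi:=Q-\sum_a\iota_aW_a\to0\ \text{ in }L^\infty.
\end{equation}

\begin{lemma}\label{lem:loc}
Let $\beta\in\{1,3\}$, and let $\pi_a$ be the $L^2$-projection onto $\ker(-\Delta+1-\beta W_a^2)$. Let
$L=-\Delta+1-\mc V$ with $\mc V$ real and $\|\mc V-\beta\sum_aW_a^2\|_{L^\infty}\to0$. For large $\ell$,
\[ \|f\|_{H^1}\lesssim\|Lf\|_{L^2}+\sum_a\|\pi_af\|_{L^2},\qquad f\in H^2. \]
If $\beta=1$, then also $L\ge-o(1)$.
\end{lemma}

\begin{proof}
Choose a partition $\chi_0^2+\sum_a\chi_a^2=1$, where $\chi_a=1$ on $B(z_a,\ell/4)$,
$\mathrm{supp}\,\chi_a\subset B(z_a,\ell/3)$, and all first and second derivatives are $O(1/\ell)$. We have
$\mc V=\beta W_a^2+o(1)$ on $\mathrm{supp}\,\chi_a$ and $\mc V=o(1)$ on $\mathrm{supp}\,\chi_0$. The Fredholm
estimate for $-\Delta+1-\beta W_a^2$, applied to $\chi_af$, gives
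\[ \|\chi_af\|_{H^1}\lesssim\|\chi_aLf\|_{L^2}+\|\pi_af\|_{L^2}
+o(1)\|f\|_{H^1(\mathrm{supp}\,\chi_a)}+e^{-\ell/8}\|f\|_{L^2}. \]
Similarly, $\|\chi_0f\|_{H^1}\lesssim\|\chi_0Lf\|_{L^2}+o(1)\|f\|_{H^1}$. We sum the squares and absorb the
small terms. The last claim follows from $-\Delta+1-W_a^2\ge0$ and the IMS localization formula.
\end{proof}

\subsection{Balance of forces}
For $a\ne b$ we have $\|e^{-|x-z_a|-|x-z_b|}\|_{L^1\cap L^2}=\tO(e^{-\ell})$. With
$Q_0:=\sum_a\iota_aW_a$, the remainder $\varphi$ satisfies
\[ \big(-\Delta+1-(Q^2+QQ_0+Q_0^2)\big)\varphi=Q_0^3-\sum_a\iota_aW_a^3=\tO(e^{-\ell})\quad\text{in }L^2. \]
By \eqref{eq:center} we also have $\la\varphi,\nabla W_a\ra=\tO(e^{-\ell})$. Lemma \ref{lem:loc} with $\beta=3$
yields $\|\varphi\|_{H^1}=\tO(e^{-\ell})$.

We shall use the following rule twice. Consider a product of four functions, each of which is either
$O(e^{-|x-z_a|})$ for some label $a$, or $\tO(e^{-\ell})$ in $H^1$. Then
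\begin{equation}\label{eq:rule}
\text{its integral is $\tO(e^{-2\ell})$ unless three of the factors have the same label.}
\end{equation}
Indeed, if no label occurs three times, the factors can be grouped into two pairs whose products are
both $\tO(e^{-\ell})$ in $L^2$.

The interaction of two bumps is described by the radial function $\Phi:=W^3*W$. It satisfies
$(1-\Delta)\Phi=W^3*W^3$, and the right-hand side is positive and $O(e^{-2r})$, $r=|x|$. Hence
$\Phi\gtrsim e^{-r}/r$ and $(r\Phi)''-r\Phi=O(re^{-2r})$ for large $r$. Variation of constants gives
\begin{equation}\label{eq:Phi}
\Phi(r)\simeq r^{-1}e^{-r},\qquad-\Phi'(r)/\Phi(r)=1+r^{-1}+O(re^{-r}).
\end{equation}

\begin{lemma}\label{lem:force}
There is a number $\Phi_*\simeq\ell^{-1}e^{-\ell}$ such that, uniformly over the edges $ab$,
\[ c_{ab}:=\frac{\iota_a\iota_b\Phi(z_a-z_b)}{\Phi_*}=\big(1+o(\ell^{-1})\big)\cdot
\begin{cases}1&\text{on the inner polygon},\\ \sigma&\text{on the spokes},\\
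-1&\text{on the outer polygon}.\end{cases} \]
\end{lemma}

\begin{proof}
Write $Q=\iota_aW_a+h_a$. Testing Eq.~\eqref{eq:Q} with $\nabla W_a$ gives
$\la Q^3-3W_a^2Q,\nabla W_a\ra=0$, that is,
\[ \int(3\iota_aW_ah_a^2+h_a^3)\nabla W_a\,dx=0. \]
We expand $h_a=\sum_{b\ne a}\iota_bW_b+\varphi$ and apply \eqref{eq:rule}. This leaves
\[ \sum_{b\ne a}\iota_b\nabla\Phi(z_a-z_b)=\tO(e^{-2\ell}). \]
Call $|\Phi'(|z_a-z_b|)|\simeq\ell^{-1}e^{-\ell}$ the tension of the edge $ab$. Relative to this size, the
nonadjacent vertices contribute a negligible amount. So at a vertex of degree two the two tensions
agree up to a negligible relative error.

At a corner of either polygon, the directions of the three edges differ by $o(\ell^{-1})$ from those in
the original graph. There the two polygon edges have opposite tangential components $\pm\cos(\pi/k)$ and
equal radial components of modulus $\sigma/2$, and their other ends carry equal signs. Up to factors
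$1+o(\ell^{-1})$, their tensions are therefore equal, and that of the spoke is $\sigma$ times as large.
Different spokes are congruent by symmetry. Finally, all edges have length $\ell+O(1)$. By
\eqref{eq:Phi}, the ratio $\Phi/|\Phi'|$ is thus the same for all of them up to $O(\ell^{-2})$.
\end{proof}

\subsection{Verification of the spectral conditions}

\begin{proof}[Proof of Proposition \ref{prop:adm}]
\emph{Condition} (a). Suppose that $f$ is real, $L_-f=0$, $f\perp Q$ and $\|f\|_{L^2}=1$. Set
\[ p_a:=\iota_a\la f,W_a\ra/\|W\|_{L^2}^2=O(1),\qquad\psi:=f-\sum_ap_a\iota_aW_a. \]
We have $L_-W_a=-(2\iota_aW_ah_a+h_a^2)W_a=\tO(e^{-\ell})$ in $L^2$. So $\|L_-\psi\|_{L^2}$ and
$\la\psi,W_a\ra$ are $\tO(e^{-\ell})$, and Lemma \ref{lem:loc} with $\beta=1$ gives
$\|\psi\|_{H^1}=\tO(e^{-\ell})$. Since $L_-Q=0$,
\[ 0=-\la L_-W_a,f-p_aQ\ra=\int(2\iota_aW_ah_a+h_a^2)W_a
\Big(\sum_{b\ne a}(p_b-p_a)\iota_bW_b+\psi-p_a\varphi\Big)dx. \]
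By \eqref{eq:rule}, $\sum_{b\ne a}\iota_b\Phi(z_a-z_b)(p_b-p_a)=\tO(e^{-2\ell})$. Writing $\approx$ for
equality up to a negligible error, we arrive at Kirchhoff's law
\[ \sum_{b\text{ adjacent to }a}c_{ab}(p_b-p_a)\approx0\quad\text{for every }a. \]

Up to negligible errors, the current $c_{ab}(p_b-p_a)$ is thus constant along each spoke and along each
side of the outer polygon. Let $r_1,r_2,r_3$ be the sums of $1/|c_{ab}|$ over a side of the inner
polygon, a spoke, and a side of the outer polygon. By symmetry they do not depend on which side or
spoke is chosen. Lemma \ref{lem:force} gives
\[ r_1=1+o(\ell^{-1}),\qquad r_2=\tfrac m\sigma(1+o(\ell^{-1})),\qquad r_3=2n(1+o(\ell^{-1})). \]
The values $p_j^-$, $p_j^+$, $j\in\mathbb Z/k\mathbb Z$, at the inner and outer corners satisfy
\[ \frac{p_{j+1}^--2p_j^-+p_{j-1}^-}{r_1}+\frac{p_j^+-p_j^-}{r_2}\approx0,\qquad
-\frac{p_{j+1}^+-2p_j^++p_{j-1}^+}{r_3}+\frac{p_j^--p_j^+}{r_2}\approx0. \]
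On the $\nu$-th discrete Fourier mode, with $\lambda_\nu:=4\sin^2(\pi\nu/k)$, the matrix of this system is,
up to a sign,
\[ \begin{pmatrix}\lambda_\nu/r_1+1/r_2&-1/r_2\\-1/r_2&1/r_2-\lambda_\nu/r_3\end{pmatrix},
\quad\text{with determinant}\quad\frac{\lambda_\nu(r_3-r_1-\lambda_\nu r_2)}{r_1r_2r_3}. \]
By \eqref{eq:closure},
\[ \frac{r_3-r_1-\lambda_\nu r_2}{\sigma m}=\frac{\ell}{\bar\ell}-\frac{\lambda_\nu}{\sigma^2}+o(\ell^{-1})
=1-\frac{\lambda_\nu}{\sigma^2}+\frac{|\log\sigma|+o(1)}{\ell}. \]
For $\nu=\pm1$ we have $\lambda_\nu=\sigma^2$, and for the other nonzero modes $\lambda_\nu/\sigma^2$ is a
constant larger than $1$. In both cases the last expression has modulus $\gtrsim\ell^{-1}$. So the inverse
matrix is $\tO(1)$, and all nonzero modes of $p^\pm$ are negligible. The zero mode shows that the means of
$p^+$ and $p^-$ agree up to a negligible error. Hence all currents are negligible, and $p_a\approx p$ for
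a single number $p$. Then $\|f-pQ\|_{L^2}\approx0$ and $1=\la f,f-pQ\ra\approx0$, which is absurd for large
$\ell$.

\emph{Condition} (b). Let $AU=i\lambda U$ with $U\ne0$, $\lambda\in\R$ and $|\lambda|\ge1$, i.e.,
$L_-U_2=i\lambda U_1$ and $L_+U_1=-i\lambda U_2$. Then $U_2\neq0$, and we normalize $\|U_2\|_{L^2}=1$. The
equations imply
\[ L_+L_-U_2=\lambda^2U_2,\qquad B(U,\bar U)=2\la L_-U_2,U_2\ra. \]
Suppose that $\la L_-U_2,U_2\ra\le0$. Since $\|Q\|_{L^\infty}\lesssim1$, we get $\|U_2\|_{H^1}\lesssim1$. By
Lemma \ref{lem:loc} there is a positive $\epsilon=o(1)$ with $L_-+\epsilon\ge0$. The Cauchy--Schwarz
inequality for this form gives $\|L_-U_2\|_{H^{-1}}\lesssim\epsilon^{1/2}$. By Eq.~\eqref{eq:Q} we have
$\|Q\|_{W^{1,\infty}}\lesssim1$, so $L_+:H^{-1}\to H^{-3}$ is bounded uniformly in $\ell$. Hence
$\|U_2\|_{H^{-3}}\lesssim\epsilon^{1/2}$ and
\[ 1=\|U_2\|_{L^2}\le\|U_2\|_{H^{-3}}^{\frac14}\|U_2\|_{H^1}^{\frac34}\lesssim\epsilon^{\frac18}, \]
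a contradiction for large $\ell$.
\end{proof}

Theorem \ref{thm:S} now follows from Theorem \ref{thm:general} and Proposition \ref{prop:adm}.

\subsection{Failure of resolution with fixed profiles}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $Q$ be the bound state of Theorem \ref{thm:S}. Join the consecutive points of a dense sequence in
$SO(3)$ by shortest geodesics, each traversed in unit time by means of a fixed smooth cut-off. This gives
a path $\Gamma$ with bounded first and second derivatives which accumulates at every point of $SO(3)$.
Let $u$ be the solution from Theorem \ref{thm:S} or \ref{thm:KG} for $R(t)=\Gamma(c\log t)$ with $c>0$
small. It has the limiting behavior stated in the corollary.

Suppose that $u$ also decomposes as in Conjecture \ref{conj}. Free waves of finite energy tend to zero
in $L^4$. After changing the phases $\gamma_j$ we therefore have
\[ \Big\|Q_{R(t)}-\sum_{j=1}^ne^{i\gamma_j(t)}\Psi_j(\cdot-x_j(t))\Big\|_{L^4}\to0. \]
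If $|x_j(t)|\to\infty$ along a sequence of times tending to infinity, then translating by $x_j(t)$ and
taking weak limits gives $\Psi_j=0$. So all centers are bounded for large $t$, and hence $n=1$.
Consequently, $|Q_R|$ is a translate of $|\Psi_1|$ for every $R\in SO(3)$. Let $x_*$ be the center of mass
of $Q^2$. Every rotation of $Q^2(x_*+\cdot)$ is then a translate of this function with the same center of
mass, so it coincides with it. Thus $|Q|$ is radial about $x_*$, a contradiction.
\end{proof}

\end{document}
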